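# Changing the Order and Symmetry of Tensor PCA by Sequential Regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tensor PCA is a standard example of a gap between what is statistically possible and what is computationally feasible. At order $p$, polynomial-time methods are conjectured to need signal strength $n^{p/4}$, whether or not the spike is symmetric. Bresler and Harbuzova (2026) showed that the conjecture for symmetric spikes of order $p$ implies the one at order $q$ if $p>3q/2$ for even $q$, or if $p>3q$ for odd $q$. Their result does not reach nearby orders or asymmetric spikes. We give a reduction that treats the contracted modes of a tensor as latent variables and estimates the remaining modes by a triangular system of regressions. It shows that the conjecture at order $p$ implies the conjecture at every smaller even order and, for odd $p$, at every smaller order. It also shows that symmetric, partially symmetric and asymmetric tensor PCA of any given even order are computationally equivalent. Except between models of the same odd order, we determine exactly when a reduction can preserve both the threshold and the hidden factors. We also treat odd targets with even sources, and hypergraph block models.

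## 1 Introduction

A basic task in the analysis of multiway data is to find a rank-one signal in a noisy array. In tensor PCA (Richard and Montanari, 2014), one observes an order-$p$ tensor with side length $n$, equal to a rank-one spike of norm $\lambda$ plus standard Gaussian noise. Exhaustive search succeeds once $\lambda$ is of order $\sqrt n$. All known polynomial-time methods need $\lambda$ of order $n^{p/4}$ (Hopkins, Shi and Steurer, 2015; Zheng and Tomioka, 2015; Wein, El Alaoui and Moore, 2019). The belief that this cannot be improved is supported by low-degree calculations (Kunisky, Wein and Bandeira, 2019) and by reductions from hypergraph planted clique (Zhang and Xia, 2018; Brennan and Bresler, 2020).

This belief is a family of conjectures, one for each order and each symmetry pattern. The spike may be symmetric, $u^{\otimes p}$, or asymmetric, $u_1\otimes\cdots\otimes u_p$, or anything in between. The symmetric problem reduces to the others by rotating the modes independently. To our knowledge, no reduction was known in the opposite direction, and restricted models of computation distinguish the problems. The statistical query complexity depends on how many factors occur an odd number of times (Dudeja and Hsu, 2021). Under memory constraints, asymmetric spikes require more resources than symmetric ones (Dudeja and Hsu, 2022).

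The best known comparison between orders is that of Bresler and Harbuzova (2026, Section 2.1). They contract two copies of the data along common modes and prove a central limit theorem for the resulting Gram matrix. For symmetric spikes with random sign entries, they show that hardness at order $p$ implies hardness at order $q$ when $q$ is even and $p>3q/2$, or when $q$ is odd and $p>3q$. Thus order 4 follows from order 7, and order 3 from order 10. For sparse noisy parities they obtain a larger range, namely all $p>q$ for even $q$, and all odd $p>q$ and all $p\ge 2q$ for odd $q$.

In this article, we prove this larger range for tensor PCA, and we show that at even orders the symmetry pattern is computationally irrelevant. The reductions hold for every choice of unit factors and return the same factors. They therefore apply to any prior, and to recovery as well as detection. They also preserve the threshold up to constants, so that signals of size $o(n^{p/4})$ correspond to signals of size $o(n^{q/4})$. A converse shows that our order and parity conditions are necessary for reductions of this kind.

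Several ingredients come from earlier work. Contraction as a way to change the order is due to Bresler and Harbuzova (2026). Splitting a Gaussian observation, randomizing a factor by a linear map, and adding noise to restore an identity covariance are standard (Brennan, Bresler and Huleihel, 2018; Brennan and Bresler, 2019, 2020). Treating one side of an array as latent and the other as a parameter is also used for block models by Wang et al. (2020). Our regressions are those of the modified Cholesky decomposition (Pourahmadi, 1999). The closest result to our matrix step is that of Bresler and Harbuzova (2025), who use Gram–Schmidt orthogonalization to map sparse spiked covariance models to spiked Wigner models over part of the parameter range.

Section 2 presents the regression algorithm and its guarantee. Section 3 gives the classification and its consequences for hardness. Section 4 contains two extensions, Section 5 works through examples, and Section 6 states what remains open. All proofs are in the supplementary materials.

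## 2 Sequential Regression with a Latent Factor

Let $u=(u_1,\ldots,u_r)$ be unit vectors in $\mathbb R^n$, where $n\ge2$. A *pattern* is a vector $\alpha\in\mathbb Z_{\ge0}^r$, and its order is $|\alpha|=\sum_j\alpha_j$. Write $u^\alpha=u_1^{\otimes\alpha_1}\otimes\cdots\otimes u_r^{\otimes\alpha_r}$, with $u^0=1$. An array is *standard* if its entries are independent $N(0,1)$ variables, and $Z$ always denotes a standard array of the appropriate size. Let $P_\alpha(\eta,u)$ be the law of
$$
T=\eta\, n^{|\alpha|/4}\,u^\alpha+Z, \tag{1}
$$
and let $P_\alpha^0$ be the law of $Z$. The parameter $\eta$ is the ratio of the signal strength to the conjectured threshold, and it is given to all algorithms.

For a symmetric spike, symmetrizing (1) loses only an independent pure-noise component, which can be regenerated. So the model with symmetric noise is covered as well. As is usual for such reductions, we allow exact real arithmetic, standard matrix factorizations and Gaussian sampling.

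Unfolding (1) gives a $d\times L$ matrix $X=\lambda ab^\top+Z$ with unit vectors $a$ and $b$. Our aim is to turn it into a $d\times d$ matrix with spike $aa^\top$ and independent noise, even when $L$ is comparable to $d$.

We treat $a$ as the parameter and $b$ as latent. Multiplying on the right by a Gaussian matrix makes $b$ Gaussian. Once it is integrated out, the columns become $N$ independent draws from $N(0,I+\theta vv^\top)$, where $v$ is a random rotation of $a$. Let $y_i\in\mathbb R^N$ be the $i$th row of this new matrix $Y$, and let $Y_i$ be the matrix of its first $i-1$ rows. Put $v_{<i}=(v_1,\ldots,v_{i-1})^\top$ and $s_i=\|v_{<i}\|^2$. Gaussian conditioning gives
$$
y_i\mid Y_i\sim N(Y_i^\top h_i,\ \sigma_i^2I_N),\qquad
h_i=\frac{\theta v_i\,v_{<i}}{1+\theta s_i},\qquad
\sigma_i^2=1+\frac{\theta v_i^2}{1+\theta s_i}. \tag{2}
$$
This is a linear model whose coefficient vector is proportional to a row of the lower triangle of $vv^\top$. Its least squares estimate is exactly Gaussian given the design. Adding noise with the complementary covariance then removes almost all dependence on the design, and hence on the earlier regressions.

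**Algorithm 1: Sequential regression.**

*Input:* a $d\times L$ matrix $X$ and a value $\lambda>0$. Set $N=32L$ and $\theta=\lambda^2/(4N)$.

*Step 1.* Draw a Haar orthogonal $d\times d$ matrix $U$, a standard $L\times N$ matrix $\Gamma$, and a standard $d\times N$ matrix $Z'$. If $\|\Gamma\|_{\rm op}\le2\sqrt N$, set
$$
Y=\frac{UX\Gamma}{2\sqrt N}+Z'\Big(I_N-\frac{\Gamma^\top\Gamma}{4N}\Big)^{1/2}.
$$
Otherwise set $Y=Z'$.

*Step 2.* For $i=2,\ldots,d$, let $S_i=Y_iY_i^\top$, $t_i=(i-1)/d$ and $\kappa_i=(1+\theta t_i)\sqrt N/4$. If $S_i\succeq(N/4)I$, set
$$
w_i=\kappa_iS_i^{-1}Y_iy_i+\xi_i,\qquad \xi_i\sim N(0,\,I-\kappa_i^2S_i^{-1}),
$$
using fresh randomness for $\xi_i$. Otherwise draw $w_i\sim N(0,I_{i-1})$.

*Step 3.* Form the symmetric matrix $M$ with $(M_{i1},\ldots,M_{i,i-1})^\top=w_i$ and independent $N(0,2)$ diagonal entries. Draw an antisymmetric matrix $A$ with independent $N(0,1)$ entries above the diagonal. Return $W=(U^\top MU+A)/\sqrt2$.

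**Theorem 1.** *Let $2\le d\le2L$ and $\delta=\lambda^2/\sqrt{dL}\le2$. If $X$ is standard, then the output $W$ of Algorithm 1 is standard. If $X=\lambda ab^\top+Z$ for any unit vectors $a$ and $b$, then*
$$
d_{\rm TV}\Big(W,\ \frac{\lambda^2}{128\sqrt L}\,aa^\top+Z\Big)\le\delta+e^{-L}.
$$

Stacking two unfoldings with a common column factor gives the following contraction rule.

**Corollary 1.** *Let $\varphi,\psi,\chi$ be patterns with $|\chi|\ge\max(|\varphi|,|\psi|,1)$, and let $\eta_1,\eta_2\in(0,1]$. There is a polynomial-time algorithm with the following properties. For every $u$, it maps independent draws from $P_{\varphi+\chi}(\eta_1,u)$ and $P_{\psi+\chi}(\eta_2,u)$ to within total variation distance $\eta_1^2+\eta_2^2+e^{-n}$ of*
$$
P_{\varphi+\psi}(\eta_1\eta_2/128,\ u).
$$
*It maps independent standard inputs to a standard output.*

To compare this with the earlier approach, consider reducing order $p$ to an even order $q$. The unfolding has $d=n^{q/2}$ rows and $L=n^{p-q/2}$ columns, so the condition $p>3q/2$ says that $L\gg d^2$. We use no central limit theorem, and $L\ge d$ suffices. In particular, Corollary 1 allows the output to have the same order as the input. This is what lets us repeat the contraction until all the factors coincide.

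## 3 Reduction Results

Fix a source pattern $\alpha$ of order $p$, with $\alpha_j\ge1$ for all $j$, and a target pattern $\beta$ of order $q\ge2$. We consider two conditions.

**(A)** $q\le p$.

**(B)** Either $\beta\equiv0\pmod2$ or $\beta\equiv\alpha\pmod2$, coordinatewise.

**Theorem 2.** *Assume (A) and (B), and assume that $q<p$ if $p$ is odd. There are constants $c\in(0,1]$, $m\ge1$ and $C$, depending only on $p$, and a randomized polynomial-time algorithm $\mathcal R$, such that for all $\eta\in(0,1]$,*
$$
\mathcal R P_\alpha^0=P_\beta^0,\qquad
\sup_u d_{\rm TV}\big(\mathcal RP_\alpha(\eta,u),\ P_\beta(c\eta^m,u)\big)\le C(\eta^2+e^{-n}).
$$

The proof is in Section A3. For example, when $p$ is even, $u_1\otimes\cdots\otimes u_p$ can be turned into $u_1^{\otimes p}$. Since $\eta$ is only raised to a fixed power, every target strength tending to zero is reached from a source strength tending to zero.

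The next result shows that neither condition can be dropped, even with unlimited computation.

**Theorem 3.** *Suppose that (A) or (B) fails. Let $0\le\varepsilon<1/4$ and $\eta_n\in[0,1]$. For any sequence of randomized maps $\mathcal R_n$,*
$$
\liminf_{n\to\infty}\ \sup_u\ d_{\rm TV}\big(\mathcal R_nP_\alpha(\eta_n,u),\ P_\beta(n^{-\varepsilon},u)\big)\ge\tfrac12 .
$$

Thus, unless $p=q$ is odd, (A) and (B) characterize the existence of a reduction that keeps the factors and preserves the threshold.

We now turn to the hardness conjectures. Draw the factors independently and uniformly, either from the unit sphere or from $\{\pm n^{-1/2}\}^n$. An algorithm solves *detection* if the sum of its two error probabilities in testing $P_\alpha^0$ against (1) tends to zero. It solves *recovery* if it returns a unit vector $\hat u$ with $|\langle\hat u,u_1\rangle|\to1$ in probability. Fix either prior and either task, and consider the statement

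> $\mathsf H(\alpha)$: for every $\varepsilon>0$, no polynomial-time algorithm solves the task at $\eta=n^{-\varepsilon}$.

We write $\mathsf H(p)$ for the symmetric pattern of order $p$, and we consider only patterns that contain $u_1$.

**Corollary 2.**

1. *Under the assumptions of Theorem 2, $\mathsf H(\alpha)$ implies $\mathsf H(\beta)$.*
2. *For even $p$, the statements $\mathsf H(\alpha)$ with $|\alpha|=p$ are all equivalent.*
3. *If $2\le q<p$, and $q$ is even or $p$ is odd, then $\mathsf H(p)$ implies $\mathsf H(q)$.*

*The same conclusions hold if $\mathsf H$ is replaced by the stronger statement that the task is hard for every sequence $\eta_n\to0$.*

So an algorithm that beats the threshold for symmetric tensors of order 4 by a polynomial factor would do so for every pattern of every order $p\ge4$. Part 2 also shows that, at even orders, the dependence on symmetry found in restricted models does not affect whether a polynomial-time algorithm can beat the threshold.

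## 4 Extensions

We first consider an even source and an odd target. Condition (B) then fails, but we may change the hidden vector by regarding $u_1\otimes u_1$ as a single vector of length $n^2$.

**Corollary 3.** *If $q\ge2$ and $|\alpha|\ge2q$, then $\mathsf H(\alpha)$ implies $\mathsf H(q)$. The same holds for the stronger statement in Corollary 2.*

Next we consider binary data. In the *$p$-partite parity block model*, there are $p$ groups of $n$ nodes, with label vectors $x_1,\ldots,x_p\in\{\pm1\}^n$. The hyperedges $(i_1,\ldots,i_p)$ appear independently with probabilities $(1+\rho\,x_{1,i_1}\cdots x_{p,i_p})/2$. In the *ordinary $q$-uniform model*, there is one group with labels $x$, and each set $\{i_1,\ldots,i_q\}$ of distinct nodes appears independently with probability $(1+\rho' x_{i_1}\cdots x_{i_q})/2$. The null models have $\rho=0$ and $\rho'=0$.

**Corollary 4.** *Let $2\le q\le p$ with $q$ even, let $0<\rho\le n^{-p/4}$, and put $\eta=\rho n^{p/4}/(1+2\sqrt{p\log n})$. There is a polynomial-time algorithm that maps the $p$-partite model, uniformly in the labels, to within total variation distance $o(1)$ of the ordinary $q$-uniform model with labels $x_1$ and*
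$$
\rho'=2\Phi(c\eta^mn^{-q/4})-1 .
$$
*Here $\Phi$ is the standard normal distribution function, and $c,m$ are as in Theorem 2. The algorithm maps the null model to within $o(1)$ of the null model.*

## 5 Examples

**Asymmetric to symmetric at order 4.** Split a tensor with spike $u_1\otimes u_2\otimes u_3\otimes u_4$ into two independent copies and contract the last two modes. After the modes are reordered, the new spike is $u_1\otimes u_1\otimes u_2\otimes u_2$. Repeating the operation gives $u_1^{\otimes4}$, with relative strength of order $\eta^4$.

**Order 5 to order 3.** Contracting three modes of two copies of $u^{\otimes5}$ gives $u^{\otimes4}$. Contracting three modes of this tensor with a third copy of $u^{\otimes5}$ gives $u^{\otimes3}$, with relative strength of order $\eta^3$.

Table 1 collects the consequences of Corollaries 2 and 3 for small orders.

| Target order $q$ | Bresler and Harbuzova (2026) | This article |
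|---|---|---|
| 3 | $p\ge10$ | $p\ge5$ |
| 4 | $p\ge7$ | $p\ge5$ |
| 5 | $p\ge16$ | $p=7$ or $p\ge9$ |
| 6 | $p\ge10$ | $p\ge7$ |

*Table 1: Source orders $p>q$ for which $\mathsf H(p)$ is known to imply $\mathsf H(q)$.*

## 6 Discussion

We have shown that the tensor PCA conjecture passes from any order to every smaller even order, and from an odd order to every smaller order. At even orders it does not depend on the symmetry of the spike. Both facts follow from one contraction rule, which works whenever at least half of the modes of each input are contracted.

We do not prove that the conjectures at all orders are equivalent. Increasing the order remains open. So do passing from an even order $p$ to an odd order strictly between $p/2$ and $p$, and passing from asymmetric to symmetric spikes at the same odd order. Theorem 3 shows that these cannot be done by a reduction that preserves arbitrary factors, signs included. It does not exclude reductions that alter the hidden vector, as in Corollary 3, or that work only for a particular prior. Our classification also leaves undecided the case in which $p=q$ is odd and (B) holds, such as passing from $u\otimes u\otimes v$ to $v^{\otimes3}$.

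## References

Brennan, M. and Bresler, G. (2019). Optimal average-case reductions to sparse PCA: from weak assumptions to strong hardness. *COLT*.

Brennan, M. and Bresler, G. (2020). Reducibility and statistical-computational gaps from secret leakage. *COLT*.

Brennan, M., Bresler, G. and Huleihel, W. (2018). Reducibility and computational lower bounds for problems with planted sparse structure. *COLT*.

Bresler, G. and Harbuzova, A. (2025). Computational equivalence of spiked covariance and spiked Wigner models via Gram–Schmidt perturbation. *COLT*; arXiv:2503.02802.

Bresler, G. and Harbuzova, A. (2026). Average-case reductions for $k$-XOR and tensor PCA. arXiv:2601.19016.

Davidson, K. R. and Szarek, S. J. (2001). Local operator theory, random matrices and Banach spaces. *Handbook of the Geometry of Banach Spaces*, Vol. I.

Dudeja, R. and Hsu, D. (2021). Statistical query lower bounds for tensor PCA. *Journal of Machine Learning Research*, 22.

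Dudeja, R. and Hsu, D. (2022). Statistical-computational trade-offs in tensor PCA and related problems via communication complexity. arXiv:2204.07526.

Hopkins, S. B., Shi, J. and Steurer, D. (2015). Tensor principal component analysis via sum-of-squares proofs. *COLT*.

Kunisky, D., Wein, A. S. and Bandeira, A. S. (2019). Notes on computational hardness of hypothesis testing: predictions using the low-degree likelihood ratio. arXiv:1907.11636.

Ma, Z. and Wu, Y. (2015). Computational barriers in minimax submatrix detection. *Annals of Statistics*, 43.

Pourahmadi, M. (1999). Joint mean-covariance models with applications to longitudinal data: unconstrained parameterisation. *Biometrika*, 86.

Richard, E. and Montanari, A. (2014). A statistical model for tensor PCA. *NeurIPS*.

Wang, J., Zhang, J., Liu, B., Zhu, J. and Guo, J. (2020). Fast network community detection with profile-pseudo likelihood methods. arXiv:2011.00647.

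Wein, A. S., El Alaoui, A. and Moore, C. (2019). The Kikuchi hierarchy and tensor PCA. *FOCS*.

Zhang, A. and Xia, D. (2018). Tensor SVD: statistical and computational limits. *IEEE Transactions on Information Theory*, 64.

Zheng, Q. and Tomioka, R. (2015). Interpolating convex and non-convex tensor decompositions via the subspace norm. *NeurIPS*.

---

# Supplementary Materials

## A1 Proof of Theorem 1

We use the following bounds (Davidson and Szarek, 2001, Theorem II.13). If $G$ is a standard $k\times N$ matrix with $k\le N$, then for $t\ge0$,
$$
\mathbb P\big(s_{\max}(G)>\sqrt N+\sqrt k+t\big)\le e^{-t^2/2},\qquad
\mathbb P\big(s_{\min}(G)<\sqrt N-\sqrt k-t\big)\le e^{-t^2/2}. \tag{S1}
$$
By GOE we mean a symmetric matrix with independent entries, $N(0,1)$ above the diagonal and $N(0,2)$ on it. Its law is invariant under orthogonal conjugation. Moreover, $(\mathrm{GOE}+A)/\sqrt2$ is standard when $A$ is as in Step 3 and independent of the GOE.

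Put $\nu=\theta\sqrt N/4$, so that $\nu/\sqrt2=\lambda^2/(128\sqrt L)$. Since $\theta=\delta\sqrt{d/L}/128\le1$, we have $\kappa_i^2\le N/4$. Hence $0\preceq\kappa_i^2S_i^{-1}\preceq I$ on the event $E_i=\{S_i\succeq(N/4)I\}$, and Step 2 is well defined. Let $\mathcal F_{i-1}$ be generated by $U$, $y_1,\ldots,y_{i-1}$ and $w_2,\ldots,w_{i-1}$.

**The null case.** Given $U$ and $\Gamma$, the rows of $Y$ are independent centered Gaussian vectors with covariance $I_N$. So $Y$ is standard and independent of $U$. On $E_i$, the vector $\kappa_iS_i^{-1}Y_iy_i$ has conditional law $N(0,\kappa_i^2S_i^{-1})$ given $\mathcal F_{i-1}$. Therefore $w_i\mid\mathcal F_{i-1}\sim N(0,I)$, both on $E_i$ and off it. It follows that $M$ is a GOE independent of $U$, and that $W$ is standard.

**The spiked case: Step 1.** Let $v=Ua$ and $g=\Gamma^\top b$. Then $v$ is uniform on the unit sphere, $g\sim N(0,I_N)$, and the two are independent. Given $U$ and $\Gamma$ with $\|\Gamma\|_{\rm op}\le2\sqrt N$, the same covariance calculation gives
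$$
Y\overset{d}{=}\sqrt\theta\,vg^\top+Z .
$$
By (S1), the norm condition fails with probability at most $\exp\{-(\sqrt{32}-1)^2L/2\}\le e^{-L}$. At a cost of $e^{-L}$ in total variation, we may therefore assume that, given $U$, the columns of $Y$ are independent $N(0,\Sigma)$ vectors with $\Sigma=I+\theta vv^\top$.

Write $Y=\Sigma^{1/2}G$ with $G$ standard. Then $YY^\top\succeq s_{\min}(G)^2I$, and every $S_i$ is a principal submatrix of $YY^\top$. Since $\sqrt d\le\sqrt N/4$, applying (S1) with $t=\sqrt N/4$ gives
$$
\mathbb P(E_i^c\mid U)\le e^{-N/32}=e^{-L}. \tag{S2}
$$

**The spiked case: Step 2.** The identity
$$
(I+\theta v_{<i}v_{<i}^\top)^{-1}v_{<i}=\frac{v_{<i}}{1+\theta s_i}
$$
and the formula for a conditional Gaussian law give (2). The same conditional law holds given $\mathcal F_{i-1}$, because $w_2,\ldots,w_{i-1}$ depend only on $Y_i$ and on independent auxiliary noise. Hence, on $E_i$,
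$$
w_i\mid\mathcal F_{i-1}\sim N(\kappa_ih_i,\ I+D_i),\qquad D_i=(\sigma_i^2-1)\kappa_i^2S_i^{-1}.
$$
We compare this with $Q_i=N(\nu v_iv_{<i},I)$. The means satisfy
$$
\kappa_ih_i-\nu v_iv_{<i}=\nu\theta\,\frac{t_i-s_i}{1+\theta s_i}\,v_iv_{<i},
$$
and the covariance perturbation satisfies $0\preceq D_i\preceq\theta v_i^2I$.

For $D\succeq0$, the inequality $x-\log(1+x)\le x^2/2$ gives
$$
\mathrm{KL}\big(N(z,I+D)\,\|\,N(z',I)\big)\le\tfrac12\|z-z'\|^2+\tfrac14\|D\|_F^2 .
$$
So on $E_i$, the divergence of the conditional law of $w_i$ from $Q_i$ is at most
$$
\tfrac12\nu^2\theta^2v_i^2(s_i-t_i)^2+\tfrac14d\theta^2v_i^4 .
$$
Off $E_i$, it equals $\nu^2v_i^2s_i/2\le\nu^2v_i^2/2$. For the $i$th diagonal entry of $M$, the divergence of $N(0,2)$ from $N(\nu v_i^2,2)$ is $\nu^2v_i^4/4$.

Let $\Delta(U)$ be the divergence of the law of $M$ given $U$ from the law of $\nu vv^\top+\mathrm{GOE}$. Under the latter law, the rows of the strict lower triangle are independent with laws $Q_i$, and are independent of the diagonal. Apply the chain rule for KL divergence. By convexity, conditioning on $\mathcal F_{i-1}$ in place of $(U,w_2,\ldots,w_{i-1})$ can only increase the expectation of each term. Together with (S2), this yields
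$$
\Delta(U)\le\frac{\nu^2\theta^2}{2}\sum_{i=2}^dv_i^2(s_i-t_i)^2+\frac{d\theta^2+\nu^2}{4}\sum_{i=1}^dv_i^4+\frac{\nu^2}{2}e^{-L}. \tag{S3}
$$

**Averaging over the rotation.** The vector $(v_1^2,\ldots,v_d^2)$ is Dirichlet with all parameters equal to $1/2$. Thus $\mathbb E\sum_iv_i^4=3/(d+2)\le3/d$.

Reweighting this Dirichlet law by $dv_i^2$ changes its $i$th parameter to $3/2$. Under the reweighted law, $s_i$ is Beta with parameters $(i-1)/2$ and $(d-i+3)/2$. Its mean is $(i-1)/(d+2)$, which is within $2/(d+2)$ of $t_i$, and its variance is at most $1/\{2(d+4)\}$. Therefore
$$
\mathbb E\,v_i^2(s_i-t_i)^2\le\frac1d\Big\{\frac1{2(d+4)}+\frac4{(d+2)^2}\Big\}\le\frac1{d^2}.
$$

Let $x=\nu^2/d=2\delta^2/128^2$. We have $\theta\le1$, $\theta^2=\nu^2/(2L)\le x$, and $de^{-L}\le2Le^{-L}\le1$. Taking expectations in (S3) gives
$$
\mathbb E\,\Delta(U)\le\frac x2+\frac{3x}2+\frac x2=\frac{5x}2 .
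$$
By the inequalities of Pinsker and Jensen, the corresponding total variation distance, averaged over $U$, is at most $\sqrt{5x/4}\le\delta$.

Finally, suppose that $M$ given $U$ has exactly the law of $\nu vv^\top+\mathrm{GOE}$. Then $U^\top MU$ has the law of $\nu aa^\top+\mathrm{GOE}$, and $W$ has the law of $(\nu/\sqrt2)aa^\top+Z$. Adding the errors $\delta$ and $e^{-L}$ completes the proof. $\square$

## A2 Proof of Corollary 1

Let $d_1=n^{|\varphi|}$, $d_2=n^{|\psi|}$, $L=n^{|\chi|}$ and $d=d_1+d_2$. Then $2\le d\le2L$ and $L\ge n$. Put $\lambda_j=\eta_j(d_jL)^{1/4}$ for $j=1,2$.

Unfold each input so that its columns are indexed by the modes of $\chi$, and stack the two matrices. The result is $X=\lambda ab^\top+Z$, where
$$
\lambda^2=\lambda_1^2+\lambda_2^2,\qquad
a=\frac1\lambda\begin{pmatrix}\lambda_1u^\varphi\\ \lambda_2u^\psi\end{pmatrix},\qquad b=u^\chi .
$$
Here $\delta=\lambda^2/\sqrt{dL}\le\eta_1^2+\eta_2^2\le2$.

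Run Algorithm 1 and keep the upper right $d_1\times d_2$ block. By Theorem 1, this block is within $\eta_1^2+\eta_2^2+e^{-n}$ of
$$
\frac{\lambda_1\lambda_2}{128\sqrt L}\,u^\varphi(u^\psi)^\top+Z
=\frac{\eta_1\eta_2}{128}\,n^{(|\varphi|+|\psi|)/4}\,u^\varphi(u^\psi)^\top+Z .
$$
Folding it into a tensor and reordering the modes gives the claim. The null statement follows from that of Theorem 1. $\square$

## A3 Proof of Theorem 2

Call a pattern $\pi$ *reachable* if the conclusion of Theorem 2 holds with $\pi$ in place of $\beta$, for some constants $c\in(0,1]$, $m\ge1$ and $C$. The pattern $\alpha$ is reachable by the identity map. Inequalities and minima involving patterns are coordinatewise, and $e_j$ is the $j$th coordinate vector. We first establish the following rule:
$$
\varphi+\chi\text{ and }\psi+\chi\text{ reachable},\quad|\chi|\ge\max(|\varphi|,|\psi|,1)
\quad\Longrightarrow\quad\varphi+\psi\text{ reachable}. \tag{S4}
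$$

Given $T\sim P_\alpha(\eta,u)$ and a fresh standard tensor $Z'$, the tensors $(T\pm Z')/\sqrt2$ are independent draws from $P_\alpha(\eta/\sqrt2,u)$. Apply the two assumed reductions to them, with independent randomness. The outputs are independent. Jointly, they are within $O(\eta^2+e^{-n})$ of independent draws from $P_{\varphi+\chi}(\eta_1,u)$ and $P_{\psi+\chi}(\eta_2,u)$, where
$$
\eta_j=c_j(\eta/\sqrt2)^{m_j}\le\eta/\sqrt2 .
$$
Corollary 1 adds an error of at most $\eta^2+e^{-n}$ and produces the strength $\eta_1\eta_2/128=c\eta^{m_1+m_2}$, for a constant $c\in(0,1]$. Each operation maps standard inputs to standard outputs. This proves (S4).

Let $\ell=\lfloor p/2\rfloor$. We treat the two alternatives in (B) in turn.

**Even targets.** We show that $2\gamma$ is reachable whenever $1\le|\gamma|\le\ell$.

Suppose that $\pi$ is reachable, $|\pi|\ge2\ell$, $\varphi\le\pi$ and $|\varphi|\le\ell$. Taking $\psi=\varphi$ and $\chi=\pi-\varphi$ in (S4) shows that $2\varphi$ is reachable.

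We use this to construct reachable patterns $\pi_t$ with
$$
|\pi_t|\ge2\ell,\qquad\pi_t\ge\min(\gamma,2^t).
$$
We may take $\pi_0=\alpha$, since all coordinates of $\alpha$ are positive. Given $\pi_t$, choose $\varphi_t$ such that $\min(\gamma,2^t)\le\varphi_t\le\pi_t$ and $|\varphi_t|=\ell$. This is possible because $|\gamma|\le\ell\le|\pi_t|$. Then $\pi_{t+1}=2\varphi_t$ is reachable, has order $2\ell$, and is at least $\min(\gamma,2^{t+1})$.

Once $2^t\ge\ell$, we have $\pi_t\ge\gamma$. A last application with $\varphi=\gamma$ shows that $2\gamma$ is reachable. This covers every $\beta\equiv0\pmod2$ satisfying (A).

**Targets with the parity of the source.** Now let $\beta\equiv\alpha\not\equiv0\pmod2$. Write $\alpha=\omega+2\gamma$ and $\beta=\omega+2\gamma'$, where $\omega\in\{0,1\}^r$ is nonzero. By (A), $|\gamma'|\le|\gamma|$.

Let $\pi\equiv\alpha\pmod2$ be a reachable pattern of order $k\le p$ with $\pi_j\ge2$ for some $j$. Since $\omega\ne0$, we have $k\ge3$. Choose $\chi$ with $2e_j\le\chi\le\pi$ and $|\chi|=\lceil k/2\rceil$, and put $\varphi=\pi-\chi$. Then $|\varphi|\le|\chi|$. Two moves are available.

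- *Deleting a pair.* Take $\psi=\chi-2e_j$. Then $\psi+\chi=2(\chi-e_j)$ is reachable by the even case, because $1\le|\chi|-1\le\ell$. By (S4), $\pi-2e_j$ is reachable.
- *Replacing a pair.* Suppose that $\lceil k/2\rceil\le\ell$, and take $\psi=\chi-2e_j+2e_i$ for any $i$. Then $|\psi|=|\chi|$, and $\psi+\chi=2(\chi-e_j+e_i)$ is reachable by the even case. By (S4), $\pi-2e_j+2e_i$ is reachable.

Starting from $\alpha$, delete $|\gamma|-|\gamma'|$ pairs. The resulting pattern has order $q$. Our assumption that $q<p$ for odd $p$ ensures that $\lceil q/2\rceil\le\ell$. We may therefore replace pairs one at a time until we reach $\beta$.

The number of uses of (S4) is bounded in terms of $p$, and each takes time polynomial in $n$. There are finitely many pairs $(\alpha,\beta)$ for each $p$, so the constants are bounded in terms of $p$. Finally, the map
$$
T\mapsto tT+\sqrt{1-t^2}\,Z',\qquad 0\le t\le1, \tag{S5}
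$$
multiplies the signal strength by $t$ and preserves the null law. We can thus use the smallest $c$ and the largest $m$ for all these pairs. $\square$

## A4 Proof of Theorem 3

It suffices to find $u$ and $u'$, depending on $n$, for which the two source laws have total variation distance tending to zero and the two target laws have distance tending to one. The triangle inequality and data processing then give the claim. Recall that
$$
d_{\rm TV}\big(N(z,I),N(z',I)\big)=2\Phi(\|z-z'\|/2)-1 .
$$

Suppose that (B) fails. Over $\mathbb F_2$, the vector $\beta$ is then outside the span of $\alpha$. So there is $\zeta\in\{0,1\}^r$ with $\langle\zeta,\alpha\rangle$ even and $\langle\zeta,\beta\rangle$ odd. Put $u_j'=(-1)^{\zeta_j}u_j$. The source laws coincide, while the target means are at distance $2n^{q/4-\varepsilon}\to\infty$.

Suppose that (A) fails, so that $q\ge p+1$. Let $\kappa=(1/4-\varepsilon)/2>0$, and choose $j$ with $\beta_j\ge1$. Let $u'$ agree with $u$ except that $\|u_j-u_j'\|=n^{-p/4-\kappa}$. Telescoping gives $\|u^\alpha-u'^\alpha\|\le\alpha_j\|u_j-u_j'\|$, so the source means are within $pn^{-\kappa}\to0$ of each other. Since $0\le\langle u_j,u_j'\rangle\le1$,
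$$
\|u^\beta-u'^\beta\|^2=2-2\langle u_j,u_j'\rangle^{\beta_j}\ge\|u_j-u_j'\|^2 .
$$
The target means are therefore at distance at least $n^{(q-p)/4-\varepsilon-\kappa}\ge n^\kappa\to\infty$. $\square$

## A5 Proofs of Corollaries 2 and 3

Suppose that a polynomial-time algorithm solves the task for $\beta$ at strength $n^{-\varepsilon}$. Apply Theorem 2 with $\eta=n^{-\varepsilon/(2m)}$. For large $n$, we have $c\eta^m\ge n^{-\varepsilon}$, and (S5) lowers the output strength to exactly $n^{-\varepsilon}$. The error is $o(1)$ uniformly in $u$, and the factors are unchanged. The composition therefore solves the same task for $\alpha$. If the algorithm instead works along a sequence $\eta_n'\to0$, take $\eta_n=(\eta_n'/c)^{1/m}\to0$. This proves part 1 of Corollary 2 in both forms. Part 3 is the case $r=1$.

For part 2, applying part 1 with $\beta=pe_1$ shows that $\mathsf H(\alpha)$ implies $\mathsf H(p)$. For the converse, start from a symmetric spike $u^{\otimes p}$. Draw independent matrices $R_1,\ldots,R_r$, which are Haar orthogonal for the spherical prior and diagonal with uniform signs for the sign prior. Apply $R_j$ to $\alpha_j$ of the modes, for each $j$. The noise remains standard, and the new factors $R_ju$ are independent draws from the prior. An estimate of $R_1u$ gives an estimate of $u$ with the same overlap. Thus $\mathsf H(p)$ implies $\mathsf H(\alpha)$.

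For Corollary 3, use Theorem 2 with $\beta=2qe_1$ and group the modes in pairs. This gives a symmetric spike of order $q$ in dimension $n^2$, with factor $u_1\otimes u_1$. The relative strength is unchanged, because $n^{2q/4}=(n^2)^{q/4}$. Apply to every mode a single random $n^2\times n^2$ matrix $R$ of the type just described. Then $x=R(u_1\otimes u_1)$ has the required prior, and detection transfers as above.

For recovery, suppose that $|\langle\hat x,x\rangle|\to1$. The matrix obtained by reshaping $R^\top\hat x$ is then within $o(1)$ of $\pm u_1u_1^\top$ in Frobenius norm. Its leading left singular vector therefore has absolute overlap tending to one with $u_1$. $\square$

## A6 Proof of Corollary 4

We first convert the binary entries to Gaussian ones, using a variant of the rejection kernels of Ma and Wu (2015) and Brennan, Bresler and Huleihel (2018). Let $\tau=2\sqrt{p\log n}$ and $\mu=\rho/(1+\tau)=\eta n^{-p/4}\le1$.

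Encode each potential hyperedge as $B\in\{\pm1\}$, with $B=1$ if it is present. Independently for each entry, draw $V=|\mu+G|$ with $G\sim N(0,1)$. Output $VS$, where $S\in\{\pm1\}$ satisfies
$$
\mathbb E(S\mid B,V)=B\min\{1,\ \tanh(\mu V)/\rho\}.
$$

In the planted model, $\mathbb EB=\rho x$, where $x\in\{\pm1\}$ is the product of the labels. If $V\le1+\tau$, then $\tanh(\mu V)\le\rho$, and so $\mathbb E(S\mid V)=x\tanh(\mu V)$. This is the conditional mean of the sign of an $N(\mu x,1)$ variable given its absolute value, and that absolute value has the law of $V$. Each output is thus within
$$
\mathbb P(V>1+\tau)\le2e^{-\tau^2/2}=2n^{-2p}
$$
of $N(\mu x,1)$ in total variation. The whole tensor is within $2n^{-p}$ of $P_\alpha(\eta,u)$, where $\alpha=(1,\ldots,1)$ and $u_j=x_j/\sqrt n$.

In the null model, each output has law $\frac12N(\mu,1)+\frac12N(-\mu,1)$. Its $\chi^2$ divergence from $N(0,1)$ is $\cosh(\mu^2)-1\le\mu^4$. The KL divergence of the whole tensor from $P_\alpha^0$ is therefore at most $n^p\mu^4=\eta^4$. This tends to zero, because $\eta\le1/(1+\tau)$.

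Now apply Theorem 2 with $\beta=qe_1$, which adds an error of $o(1)$. For each $i_1<\cdots<i_q$, include the hyperedge $\{i_1,\ldots,i_q\}$ if the corresponding output entry is positive. Under $P_\beta(c\eta^m,u)$, these entries are independent with unit variance and means $c\eta^mn^{-q/4}x_{1,i_1}\cdots x_{1,i_q}$. This gives the stated value of $\rho'$. Under $P_\beta^0$, every hyperedge is included independently with probability $1/2$. $\square$
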